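\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\Mg}{\mathcal{M}_g}
\newcommand{\Mct}{\mathcal{M}_g^{\mathrm{ct}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\floor}[1]{\left\lfloor #1\right\rfloor}
\newcommand{\ceil}[1]{\left\lceil #1\right\rceil}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\Der}{Der}

\title{Families of Curves with Isogenous Jacobians\\ in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

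\begin{document}
\maketitle

\begin{abstract}
In every positive characteristic, we prove that the largest dimension of a family of stable curves of genus $g$ whose Jacobians lie in one isogeny class is $\floor{3g/2}-2$. This number is also the dimension of the locus of supersingular stable curves.
\end{abstract}

\section{Introduction}

Over an algebraically closed field $k$ of characteristic $p>0$, one would like to know the dimensions of:
\begin{itemize}\itemsep=0pt
\item the locus of supersingular stable curves of genus $g$,
\item the largest families of stable curves of genus $g$ with mutually isogenous Jacobians,
\item the locus of supersingular smooth curves of genus $g$.
\end{itemize}
We compute the first two for all $g$ and $p$. For the third we obtain a new upper bound, but not the exact value.

Write $\Mct$ for the moduli space of stable curves of compact type, i.e., those whose Jacobian is an abelian variety. Call an abelian variety over an algebraically closed extension of $k$ \emph{isogeny-constant} if it is isogenous to one defined over $k$. Our result is:

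\begin{Theorem}\label{theorem:main}
Assume that
\begin{enumerate}\itemsep=0pt
\item[$(1)$] $k$ is an algebraically closed field of characteristic $p>0$,
\item[$(2)$] $W$ is an irreducible subvariety of $\Mct$ over $k$, with $g\ge 2$,
\item[$(3)$] the geometric generic curve of $W$ has isogeny-constant Jacobian, of $p$-rank $f$.
\end{enumerate}
Then
\begin{itemize}\itemsep=0pt
\item $\dim W\le \floor{3g/2}-2$,
\item if $p$ is odd, $\dim W\le \floor{(3g-f)/2}-2$,
\item if $p\ge 5$, $f\le g-2$ and the generic curve is smooth, $\dim W\le\floor{3(g-f)/2}-2$.
\end{itemize}
For all $p$, all $g\ge 2$ and all $0\le f\le g$, some such $W$ has dimension $\floor{(3g-f)/2}-2$. When $f=0$, it can be chosen to consist of supersingular curves.
\end{Theorem}

A supersingular Jacobian is isogenous to a power of a supersingular elliptic curve, so it is isogeny-constant.

\begin{Corollary}\label{corollary:ss}
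For all $p$ and all $g\ge2$, the supersingular locus of $\Mct$ has dimension exactly $\floor{3g/2}-2$. In particular, supersingular smooth curves of genus $g$ have at most $\floor{3g/2}-2$ moduli.
\end{Corollary}

\begin{Example}\label{example:chain}
Supersingular smooth curves of genus $2$ have one modulus in every characteristic \cite{LiOort,MoretBailly}. Write $g-f=2a+\epsilon$ with $\epsilon\in\{0,1\}$. Form a chain from $a$ such curves, $\epsilon$ supersingular elliptic curves and $f$ fixed ordinary elliptic curves, and let the nodes move. A component with $n$ nodes contributes $n+1$ moduli if it has genus $2$, and $n-1$ if it has genus $1$. The total is
\[
3a+\epsilon+f-2=\floor{(3g-f)/2}-2.
\]
Grushevsky, Mondello, Salvati Manni and Tsimerman use the same gluing in characteristic zero, where they find that $\floor{3g/2}-2$ is the largest dimension of a compact subvariety of $\Mct$ for $g\le23$ \cite{GMST}.
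\end{Example}

\begin{Example}
Supersingular curves have $p$-rank zero. Faber and van der Geer proved that the locus of stable curves of $p$-rank zero has pure dimension $2g-3$ \cite{FvdG}. For $g\ge3$, Achter and Pries proved that each of its components has large $\ell$-adic monodromy \cite{AchterPries}, so the supersingular locus has dimension at most $2g-4$. We know of no better earlier bound valid for all $g$ and $p$. Corollary~\ref{corollary:ss} improves it for every $g\ge5$, and shows that the supersingular locus has codimension exactly $\ceil{g/2}-1$ in the locus of $p$-rank zero.
\end{Example}

\begin{Example}
The bound is attained by smooth curves in genus $2$ and $3$. In genus $4$ and characteristic $2$, Dragutinovi\'c showed that the supersingular smooth curves have $3$ moduli \cite{Dragutinovic}, one fewer than the chains of Example~\ref{example:chain}. So the bound need not be sharp inside $\Mg$.
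\end{Example}

For principally polarized abelian varieties, Li and Oort showed that the supersingular locus has dimension $\floor{g^2/4}$ \cite{LiOort}. In large genus a count of dimensions predicts that this locus contains no Jacobians at all. The prediction is wrong even for smooth curves: van der Geer and van der Vlugt construct supersingular curves of every genus in characteristic $2$, often with moduli \cite{vdGvdV}. Urbanik and Yang have recently constrained how families of supersingular curves can be distributed as the prime varies \cite{UrbanikYang}. Here the prime is fixed, and may be arbitrarily small compared with the genus.

\section{Ideas of the proof}

The essential case is that of a family of smooth curves. The cotangent space of $\Mg$ at a curve $X$ is $H^0(X,\omega_X^2)$, so we need many quadratic differentials conormal to the family. We find most of them as products of $1$-forms. Such products have been used in characteristic zero to bound families of Jacobians with extra endomorphisms \cite{CGT,deJongZhang}.

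Suppose for the moment that $f=0$. The isocrystal of the family is constant, so each constant lattice in it cuts out a horizontal subspace of de Rham cohomology. A self-dual chain of lattices then produces a flag
\[
U_1\subset U_2\subset\dots\subset U_b\subset H^0(X,\omega_X),\qquad b=\ceil{g/2}+1,
\]
such that $U_iU_j$ is conormal whenever $i+j\le g+1$. In the supersingular case this is an infinitesimal counterpart of the flags of isogenies of Li and Oort \cite{LiOort}.

We must show that the conormal space has dimension at least about $3g/2$. If $U_b$ maps $X$ birationally, we follow Castelnuovo and restrict the products to a hyperplane section. The uniform position principle can fail in characteristic $p$ \cite{Rathmann}, and we replace it by a form of Kneser's addition theorem.

Otherwise $X$ is a separable double or triple covering of another curve. The covering deforms with $X$, which usually supplies the missing conormal vectors. This fails only for certain wildly ramified coverings in characteristics $2$ and $3$, and we count the parameters of those directly.

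\section{Plan of the paper}

Section~\ref{section:review} states the results that we quote. Section~\ref{section:flag} constructs the flag of $1$-forms. Section~\ref{section:birational} treats the birational case, Section~\ref{section:coverings} the coverings of small degree, and Section~\ref{section:wild} the remaining wild coverings. Section~\ref{section:final} combines the three cases and passes from smooth curves to stable curves.

\section{Review of curves and their Jacobians}\label{section:review}

\subsection{Moduli}\label{subsection:moduli}

Take a stable pointed curve over an algebraically closed extension of $k$. Its \emph{number of moduli} is the dimension of the closure of its point in the moduli space over $k$. Equivalently, it is the least transcendence degree over $k$ of an algebraically closed field of definition.

Homomorphisms and abelian subvarieties of abelian varieties over $k$ do not change when the field is extended. So every isogeny factor of an isogeny-constant abelian variety is isogeny-constant. An isogeny-constant elliptic curve is itself defined over $k$.

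Take a smooth curve of genus $g\ge2$ with $d$ moduli and isogeny-constant Jacobian. Using an \'etale chart of the moduli stack, we obtain a model $X$ over a finitely generated field $K$ of transcendence degree $d$ over $k$, with injective Kodaira--Spencer map
\[
\kappa\colon\ \Der_k(K)\longrightarrow H^1(X,T_X).
\]
Homomorphisms of abelian varieties are defined over separable extensions, and a finite separable extension of $K$ preserves injectivity of $\kappa$. So we can assume that there is an isogeny $A_0\times_kK\to J(X)$ with $A_0$ over $k$. The \emph{conormal space} $N\subset H^0(X,\omega_X^2)$ is the annihilator of the image of $\kappa$ under Serre duality. Thus
\begin{equation}\label{eq:conormal}
d=3g-3-\dim N.
\end{equation}

Let $H:=H^1_{\mathrm{dR}}(X/K)$, with its Gauss--Manin connection $\nabla$, its horizontal alternating pairing and its Hodge subspace $E:=H^0(X,\omega_X)$. For $\alpha,\beta\in E$ and $\xi\in\Der_k(K)$ we have \cite[Section~1.4]{Katz}
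\[
\langle\nabla_\xi\alpha,\beta\rangle=\pm\langle\kappa(\xi),\alpha\beta\rangle.
\]
In particular,
\begin{equation}\label{eq:criterion}
\alpha\beta\in N\quad\text{if}\quad\langle\nabla_\xi\alpha,\beta\rangle=0\text{ for all }\xi.
\end{equation}

\subsection{Dieudonn\'e modules}

Our references are \cite{BBM,deJong}. Let $\Lambda$ be the ring of Witt vectors of $k$, and let $\OO\supset\Lambda$ be a Cohen ring of $K$. The contravariant Dieudonn\'e crystal of $J(X)$ gives a free $\OO$-module $M$ of rank $2g$, with a connection and a perfect horizontal alternating pairing, whose reduction modulo $p$ is $H$.

The isogeny gives an identification $M[1/p]=D\otimes_\Lambda\OO$, where $D$ is the isocrystal of $A_0$, and the elements of $D$ are horizontal. The pairing is defined on $D$, because the pullback of the polarization to $A_0$ is defined over $k$.

After the faithfully flat extension from $\OO$ to the Witt vectors of the perfect closure of $K$, the module $M$ has semilinear operators $F$ and $V$ with $FV=VF=p$. They extend those of $D$, and the Hodge subspace becomes $VM/pM$. Lengths and intersections are compatible with this extension, and we make it without comment whenever we compute with $F$ or $V$.

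The slopes of $F$ on $D$ lie in $[0,1]$ and are symmetric about $1/2$. The slope $1$ has multiplicity $f$. Over $k$, a polarized isocrystal is determined up to isomorphism by its slopes \cite{Kottwitz}. Hence a polarized isocrystal of slope $1/2$ contains a self-dual lattice $L$ with $FL=VL$, namely the Dieudonn\'e module of a product of supersingular elliptic curves.

\subsection{Products of subspaces}

For subspaces $A$ and $B$ of a ring, $AB$ denotes the span of all products. For nonzero finite-dimensional spaces of rational sections of line bundles on a smooth connected projective curve over an algebraically closed field, comparing orders of vanishing at a point gives
\begin{equation}\label{eq:Hopf}
\dim AB\ge\dim A+\dim B-1.
\end{equation}
Clifford's theorem says that $\deg\mathcal L\ge2(h^0(\mathcal L)-1)$ for every line bundle $\mathcal L$ on such a curve with $h^0(\mathcal L)>0$ and $h^1(\mathcal L)>0$. We also need the linear form of Kneser's theorem.

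\begin{Theorem}[Hou, Leung and Xiang \cite{HLX}]\label{theorem:Kneser}
Take a finite separable field extension $R/K_1$ and nonzero $K_1$-subspaces $A,B\subset R$. Let $R'$ be the intermediate field $\{x\in R\mid xAB\subset AB\}$. Then
\[
\dim AB\ge\dim A+\dim B-[R':K_1].
\]
In particular, if $R/K_1$ has no proper intermediate field, then $AB=R$ or $\dim AB\ge\dim A+\dim B-1$.
\end{Theorem}

\section{A flag of differentials}\label{section:flag}

From here until Section~\ref{section:final}, we keep the curve $X$ of Section~\ref{subsection:moduli}, write $f$ for its $p$-rank, and put
\[
h:=g+f,\qquad b:=\min\bigl(g,\ceil{h/2}+1\bigr).
\]
In a flag, subscripts denote dimensions. We begin with the part of slope $1/2$.

Write $D=D_{<}\oplus D'\oplus D_{>}$ for the decomposition into slopes less than, equal to and greater than $1/2$. Let $2s$ be the rank of $D'$, and let $c$ be the sum of the slopes of $D_>$, counted with multiplicity. The submodule $M_+:=M\cap(D_>\otimes\OO)$ is saturated, isotropic and preserved by the connection. Its reduction $H_+\subset H$ is horizontal and isotropic. Since $VM\cap M_+=VM_+$,
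\begin{equation}\label{eq:c}
\dim(E\cap H_+)=\len(VM_+/pM_+)=c.
\end{equation}
The quotient $M':=M_+^\perp/M_+$ is a self-dual lattice in $D'\otimes\OO$, with reduction $H':=H_+^\perp/H_+$. The image $E'\subset H'$ of $E\cap H_+^\perp$ is $VM'/pM'$, of dimension $s$.

\begin{Lemma}\label{lemma:ss.flag}
There is a complete flag $U'_1\subset\dots\subset U'_s=E'$ such that $\langle\nabla_\xi U'_i,U'_j\rangle=0$ for all $\xi$ whenever $i+j\le s+1$.
\end{Lemma}

\begin{proof}
Choose a self-dual lattice $L\subset D'$ with $FL=VL$, and let $L_n:=(F^{-n}L)\otimes\OO$ for $n\in\Z$. These lattices increase with $n$, and
\[
VL_n=L_{n-1},\qquad pL_n=L_{n-2},\qquad L_n^\vee=L_{-n},\qquad \len(L_n/L_{n-1})=s.
\]
Put
\[
M_n:=M'\cap L_n,\qquad u_n:=s-\len(M_n/M_{n-1}).
\]
Then $u_n=0$ for $n\ll0$ and $u_n=s$ for $n\gg0$. By self-duality of $M'$,
\[
\len(M'/M_n)=\len\bigl((M'+L_{-n})/M'\bigr)=\len(L_{-n}/M_{-n}).
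\]
Subtracting this identity from the one for $n-1$ gives
\begin{equation}\label{eq:duality}
u_n+u_{1-n}=s.
\end{equation}

The image $H_n\subset H'$ of $M_n$ is horizontal, because the connection preserves both $M'$ and $L_n$. If $n+n'\le-2$, the pairing of $L_n$ with $L_{n'}$ is divisible by $p$, so $H_n$ is orthogonal to $H_{n'}$.

The subspace $E'\cap H_{n-2}$ contains the image of $VM_{n-1}=VM'\cap L_{n-2}$. The intersection of this lattice with $pM'$ is $pM_n$. On any lattice in an isocrystal of rank $2s$ and slope $1/2$ which it preserves, $V$ has cokernel of length $s$. Therefore
\[
\dim(E'\cap H_{n-2})\ge\len(VM_{n-1}/pM_n)=2s-\len(M_n/M_{n-1})-s=u_n.
\]

Refine the increasing chain of subspaces $E'\cap H_n$ to a complete flag. Given $1\le i\le s$, take the least $n$ with $u_n\ge i$. Then $U'_i\subset H_{n-2}$. By \eqref{eq:duality},
\[
u_{2-n}=s-u_{n-1}\ge s+1-i,
\]
so $U'_{s+1-i}\subset H_{-n}$. The subspaces $H_{n-2}$ and $H_{-n}$ are horizontal and orthogonal, which proves the lemma.
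\end{proof}

\begin{Proposition}\label{proposition:flag}
There is a flag $U_1\subset\dots\subset U_b\subset E$, defined over $K$, such that $U_iU_j\subset N$ whenever $i,j\le b$ and $i+j\le h+1$.
\end{Proposition}

\begin{proof}
Let $U_c:=E\cap H_+$, as allowed by \eqref{eq:c}, and choose any complete flag inside it. Let $U_{c+i}\subset E\cap H_+^\perp$ be the preimage of $U'_i$. We claim that
\begin{equation}\label{eq:first.flag}
U_iU_j\subset N\qquad\text{if }i,j\le c+s\text{ and }i+j\le2c+s+1.
\end{equation}
If $i\le c$ or $j\le c$, this follows from \eqref{eq:criterion}, since $H_+$ is horizontal and the whole flag lies in $H_+^\perp$. Otherwise the pairing in \eqref{eq:criterion} can be computed in $H'$, and Lemma~\ref{lemma:ss.flag} applies.

Let $t$ be the sum of $2\lambda-1$ over the slopes $\lambda$ of $D$ with $1/2<\lambda<1$, counted with multiplicity. It is a nonnegative integer. As $D_>$ has rank $g-s$, we have $2c-(g-s)=f+t$, i.e.,
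\[
2c+s=h+t.
\]
So \eqref{eq:first.flag} proves the proposition whenever $c+s\ge b$. This holds if $t=0$, for then $c+s=g$. It also holds if $t+s\ge2$, for then the integer $c+s$ is at least $h/2+1$.

The remaining case is $t=1$, $s=0$. Here $2c=h+1$ and $b\le c+1$. It suffices to find $\alpha\in E\setminus U_c$ with $\alpha U_c\subset N$, and to put $U_{c+1}:=U_c+K\alpha$. Consider $M'':=M/M_+$, a lattice in $(D/D_>)\otimes\OO$, and the $\Lambda$-lattice
\[
L'':=M''\cap(D/D_>).
\]
If $VL''\subset pM''$, then $F^{-1}L''=p^{-1}VL''\subset L''$. That is impossible, since $D/D_>$ has a positive slope when $t>0$. So some element of $VL''$ reduces to a nonzero horizontal vector of $H/H_+$ lying in the image of $E$. Lift it to $\alpha\in E$. Then $\alpha\notin U_c$, and $\nabla_\xi\alpha\in H_+$ is orthogonal to $U_c$ for every $\xi$. Now apply \eqref{eq:criterion}.
\end{proof}

\begin{Corollary}\label{corollary:easy}
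If $f\ge g-1$, then $d\le g-2$. If $f\le g-2$, then $d\le2g-3-f$.
\end{Corollary}

\begin{proof}
In the first case $N$ contains $U_gU_g$, of dimension at least $2g-1$ by \eqref{eq:Hopf}. In the second it contains $U_{h+1-b}U_b$, of dimension at least $h$. Use \eqref{eq:conormal}.
\end{proof}

In the next three sections we assume that $f\le g-2$, so that
\[
b=\ceil{h/2}+1,\qquad h+1-b=\floor{h/2}.
\]
Let $\varphi\colon X\to\mathbb P^{b-1}$ be the morphism defined by $U_b$ after removing its base divisor, and let $\mathcal L:=\varphi^*\mathcal O(1)$. Since $\omega_X\otimes\mathcal L^{-1}$ has a section, Clifford's theorem gives
\begin{equation}\label{eq:Clifford}
g\le2(b-1)\le\deg\mathcal L\le2g-2.
\end{equation}

\section{Birational linear systems}\label{section:birational}

We now estimate the span of the products when $\varphi$ is birational onto its image. The double transitivity used below is classical; see \cite{Rathmann}.

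\begin{Lemma}\label{lemma:birational}
If $\varphi$ is birational onto its image, then $\dim N\ge h+b-2$.
\end{Lemma}

\begin{proof}
Extend scalars to $\Kb$. As $X$ is not rational, $b\ge3$. Let $I$ be the variety of pairs $(x,\Pi)$, where $x\in X$ and $\Pi$ is a hyperplane through $\varphi(x)$. It is a projective bundle over $X$. Its function field $R$ contains both $\Kb(X)$ and the function field $K_1$ of the dual projective space.

A general hyperplane meets $\varphi(X)$ transversally at smooth points, so $R/K_1$ is separable of degree $\deg\mathcal L$. The triples $(x,y,\Pi)$ with $\varphi(x)\ne\varphi(y)$ and $\varphi(x),\varphi(y)\in\Pi$ form a projective bundle over an open subset of $X\times X$, hence an irreducible variety. So the Galois group of the normal closure of $R/K_1$ is doubly transitive on the points of the hyperplane section. It is therefore primitive, and $R/K_1$ has no proper intermediate field.

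Let $\zeta\in U_b\otimes K_1$ be an equation of the generic hyperplane. Fix a nonzero rational $1$-form $\alpha_0$ on $X$. Division by $\alpha_0$ and by $\alpha_0^2$ extends to $K_1$-linear maps
\[
\rho_1\colon\ U_b\otimes K_1\to R,\qquad \rho_2\colon\ N\otimes K_1\to R,
\]
compatible with products. An element of $\ker\rho_1$ is a section of $\mathcal L$ vanishing on the divisor of $\zeta$, so $\ker\rho_1=K_1\zeta$. Since $\zeta\notin U_{b-1}\otimes K_1$, the space $A:=\rho_1(U_{b-1}\otimes K_1)$ has dimension $b-1$.

We have $2(b-1)\le h+1$, so the image of $\rho_2$ contains $AA$ by Proposition~\ref{proposition:flag}. By Theorem~\ref{theorem:Kneser} and \eqref{eq:Clifford},
\[
\dim AA\ge\min(\deg\mathcal L,\,2b-3)=2b-3.
\]
By Proposition~\ref{proposition:flag} again, the kernel of $\rho_2$ contains $\zeta\cdot(U_{h+1-b}\otimes K_1)$. Hence
\[
\dim N\ge(2b-3)+(h+1-b)=h+b-2.\qedhere
\]
\end{proof}

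\section{Coverings of small degree}\label{section:coverings}

Next suppose that $\varphi$ is not birational onto its image. Let $Y$ be the normalization of the image over $K$, and let $\pi\colon X\to Y$ be the induced map, of degree $n\ge2$. This map is finite and flat, and $X$ is smooth over $K$, so $Y$ is smooth over $K$. Write $\gamma$ for its genus. Choose a nonzero $\alpha\in U_b$, so that
\[
U_b\subset K(Y)\alpha.
\]

\begin{Lemma}\label{lemma:covering}
The map $\pi$ is separable, $n\le3$, and $\Tr\alpha=0$.
\end{Lemma}

\begin{proof}
Work over $\Kb$. If $\pi$ is inseparable, $\varphi$ factors through the Frobenius twist of $X$. That curve of genus $g$ then carries a line bundle with $b$ independent sections and degree $(\deg\mathcal L)/p\le g-1$. This bundle has $h^1>0$ by Riemann--Roch, so Clifford's theorem gives $2(b-1)\le g-1$, contrary to \eqref{eq:Clifford}.

The image of $\varphi$ spans $\mathbb P^{b-1}$, so it has degree at least $b-1\ge g/2$. Hence $ng/2\le2g-2$, and $n\le3$.

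The trace on rational $1$-forms is $K(Y)$-linear and preserves regular forms. If $\Tr\alpha\ne0$, it injects $U_b$ into $H^0(Y,\omega_Y)$. But $\gamma\le(g+1)/2<b$ by the Riemann--Hurwitz formula.
\end{proof}

\begin{Lemma}\label{lemma:not.pullback}
If $\alpha$ is not the pullback of a rational $1$-form on $Y$, then $\dim N\ge h+b-2$.
\end{Lemma}

\begin{proof}
Because $\pi$ is a morphism of smooth curves over $K$, the Kodaira--Spencer classes of $X$ and $Y$ satisfy $d\pi(\kappa(\xi))=\pi^*\kappa_Y(\xi)$ in $H^1(X,\pi^*T_Y)$. So, for
\[
q\in H^0(X,\omega_X\otimes\pi^*\omega_Y)\subset H^0(X,\omega_X^2),
\]
duality gives $\langle\kappa(\xi),q\rangle=\langle\kappa_Y(\xi),\Tr q\rangle$. Thus every such $q$ of trace zero belongs to $N$.

Extend scalars to $\Kb$. If $\gamma\ge1$, take a nonzero regular form $\tau$ on $Y$, and put $P:=U_b\,\pi^*\tau$. If $\gamma=0$, take $\tau$ with divisor $-2y$ for a general point $y$. Let $P$ then consist of the products $\beta\,\pi^*\tau$, where $\beta\in U_b$ and the function $\beta/\alpha$ on $Y$ vanishes to order at least $2$ at $y$. In both cases $P\subset H^0(X,\omega_X\otimes\pi^*\omega_Y)$ has dimension at least $b-2$. Its elements have trace zero by Lemma~\ref{lemma:covering}, so $P\subset N$.

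The space $P$ lies in the line $\Kb(Y)\,\alpha\,\pi^*\tau$. The space $U_{h+1-b}U_b\subset N$ lies in the line $\Kb(Y)\,\alpha^2$, and has dimension at least $h$ by \eqref{eq:Hopf}. These lines are distinct by hypothesis, so the dimensions add.
\end{proof}

\section{Wild coverings}\label{section:wild}

We are left with the case in which $\alpha$ is pulled back from $Y$. Then $0=\Tr\alpha=n\alpha$, so $n=p\in\{2,3\}$. Here we bound $d$ by finding a field of definition of $X$. Work over $\Kb$.

Suppose that $\pi$ has $r$ wild branch points and $r'$ tame ones. Above a wild branch point $y$ lies a single point of $X$, with different exponent $\delta_y\ge p$. Put
\[
m_y:=\floor{\delta_y/p},\qquad\Delta:=\sum_y m_y\,y,\qquad m:=\deg\Delta.
\]

\begin{Lemma}\label{lemma:wild.numbers}
We have $m\ge b+1-\gamma$ and $r\le f+1$.
\end{Lemma}

\begin{proof}
A rational form on $Y$ has regular pullback exactly when it belongs to $H^0(Y,\omega_Y(\Delta))$. So this space contains $U_b$. Since $b>\gamma$, we have $m>0$, and Riemann--Roch gives $b\le\gamma+m-1$.

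The forms with at most simple poles at the wild branch points pull back to a subspace of $H^0(X,\omega_X)$ stable under the Cartier operator. Their residues form a quotient of this subspace, of dimension $r-1$, on which the Cartier operator acts by taking $p$-th roots. This action is bijective, so $r-1\le f$.
\end{proof}

The next lemma is a case of the usual count of Artin--Schreier coverings; compare \cite{Harbater,PriesZhu}.

\begin{Lemma}\label{lemma:wild.moduli}
Suppose that $Y$ and the branch points of $\pi$ are defined over an algebraically closed field $k_1\supset k$. Then $\pi$ is defined over an algebraically closed extension of $k_1$ of transcendence degree at most $m$.
\end{Lemma}

\begin{proof}
Let $Z\to Y$ be the Galois closure. Its group is $\Z/p$, or else $p=3$ and its group is $S_3$. Put $Y':=Z/(\Z/p)$. The map $Y'\to Y$ is the identity or a tame double covering, so it is defined over $k_1$. The Artin--Schreier covering $Z\to Y'$ ramifies only above the wild branch points. At such a point of $Y'$, in a local coordinate $z$ defined over $k_1$, its class has a unique representative
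\[
\sum_{0<j\le\nu,\ p\nmid j}a_jz^{-j},\qquad a_\nu\ne0.
\]
In the $S_3$ case, the involution of $Y'$ changes the sign of the class. We claim that $m_y$ coefficients determine the polar parts above $y$.

If $Y'\to Y$ is unramified above $y$, the polar part at one point above $y$ determines the polar part at the other, if there is one. Here $\delta_y=(p-1)(\nu+1)$, and the number of coefficients is $\nu-\floor{\nu/p}=\floor{\delta_y/p}$.

If $Y'\to Y$ is ramified above $y$, choose $z$ so that the involution sends it to $-z$. Then only odd $j$ occur. Computing the different of $Z\to Y$ through $Y'$ and through $X$ gives
\[
2(\nu+1)+3=1+2\delta_y,
\]
so $\delta_y=\nu+2$. Since $\nu$ is prime to $6$, the number of positive integers $j\le\nu$ prime to $6$ is $\floor{(\nu+2)/3}=m_y$. This proves the claim.

Let $k_2$ be the algebraic closure of the field generated over $k_1$ by these $m$ coefficients. Since $H^2_{\text{\'et}}(Y'_{k_2},\Z/p)=0$, there is an Artin--Schreier class over $k_2$ with the same polar parts and no other ramification. It differs from the class of $Z$ by an unramified class, which is also defined over $k_2$. So $Z\to Y$ and its intermediate coverings are defined over $k_2$.
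\end{proof}

\begin{Corollary}\label{corollary:wild}
Assume that, if $\gamma\ge2$, the curve $Y$ has at most $2\gamma-3$ moduli. Then $d\le g-1+f$ if $p=2$, and $d\le g-2$ if $p=3$.
\end{Corollary}

\begin{proof}
Enlarge the field and mark three independent generic points on $X$. The resulting pointed curve has $d+3$ moduli. Mark on $Y$ their images and the $r+r'$ branch points. This pointed curve is stable and has at most $(2\gamma-3)+(r+r'+3)$ moduli. For $\gamma=1$ this holds because $Y$ is isogeny-constant, and for $\gamma=0$ it is immediate. Lemma~\ref{lemma:wild.moduli} now gives
\[
d\le2\gamma-3+r+r'+m,
\]
while the Riemann--Hurwitz formula gives
\[
pm+r'\le2g-2-p(2\gamma-2).
\]
We combine these with Lemma~\ref{lemma:wild.numbers}. If $p=2$, then $r'=0$ and $m\le g+1-2\gamma$, so $d\le g-2+r\le g-1+f$. If $p=3$, then
\[
d\le2g+1-4\gamma+r-2m\le2g-2\gamma+f-2b\le g-2,
\]
because $2b\ge g+f+2$.
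\end{proof}

\section{The largest families}\label{section:final}

The three cases together give the following statement about smooth curves.

\begin{Theorem}\label{theorem:smooth}
Take a smooth curve of genus $g\ge2$ and $p$-rank $f$, with $d$ moduli and isogeny-constant Jacobian. Then $d\le\floor{3g/2}-2$. More precisely, one of the following holds:
\begin{enumerate}\itemsep=0pt
\item[$(1)$] $f\ge g-1$ and $d\le g-2$,
\item[$(2)$] $d\le\floor{3(g-f)/2}-2$,
\item[$(3)$] $p=3$ and $d\le g-2$,
\item[$(4)$] $p=2$ and $d\le\min(g-1+f,\ 2g-3-f)$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Each alternative implies $d\le\floor{3g/2}-2$. For $(4)$, add the two bounds to get $2d\le3g-4$.

We prove the alternatives by induction on $g$. If $f\ge g-1$, Corollary~\ref{corollary:easy} gives $(1)$. So assume $f\le g-2$. When Lemma~\ref{lemma:birational} or Lemma~\ref{lemma:not.pullback} applies, \eqref{eq:conormal} gives
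\[
d\le3g-3-(h+b-2)=3g-2-\ceil{3h/2}=\floor{3(g-f)/2}-2.
\]
Otherwise we are in the situation of Section~\ref{section:wild}. The curve $Y$ has genus $\gamma<g$, and its Jacobian is an isogeny factor of $J(X)$. If $\gamma\ge2$, then by induction $Y$ has at most $\floor{3\gamma/2}-2\le2\gamma-3$ moduli. Corollaries~\ref{corollary:wild} and~\ref{corollary:easy} give $(3)$ or $(4)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
The bound for smooth curves in characteristic $p\ge5$ is contained in Theorem~\ref{theorem:smooth}.

In general the dual graph of the geometric generic curve of $W$ is a tree. Let the component at a vertex $v$ have genus $g_v$, $p$-rank $f_v$ and $n_v$ nodes. Then
\[
\sum_v g_v=g,\qquad\sum_v f_v=f,\qquad\sum_v(n_v-2)=-2,
\]
and every component has isogeny-constant Jacobian. Put $\varepsilon:=1$ if $p$ is odd and $\varepsilon:=0$ if $p=2$. With its nodes marked, the component at $v$ has at most
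\[
\frac{3g_v-\varepsilon f_v}{2}+n_v-2
\]
moduli. For $g_v\ge2$ this follows from Theorem~\ref{theorem:smooth}. For $g_v=1$ the component is defined over $k$, so there are at most $n_v-1$ moduli. For $g_v=0$ there are at most $n_v-3$. Summing over the vertices,
\[
\dim W\le\frac{3g-\varepsilon f}{2}-2,
\]
which proves the first two bounds. The families of Example~\ref{example:chain} have the dimension claimed in the theorem, and are supersingular when $f=0$.
\end{proof}

Our method does not decide whether smooth curves attain the maximum beyond genus $3$. We expect that they never do.

\begin{Conjecture}
For $g\ge4$, every family in Theorem~{\rm\ref{theorem:main}} of dimension $\floor{3g/2}-2$ consists of singular curves.
\end{Conjecture}

\begin{thebibliography}{99}\itemsep=0pt

\bibitem{AchterPries}
Achter J.D., Pries R., Monodromy of the $p$-rank strata of the moduli space of curves, \emph{Int. Math. Res. Not.} \textbf{2008} (2008), rnn053.

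\bibitem{BBM}
Berthelot P., Breen L., Messing W., Th\'eorie de Dieudonn\'e cristalline.~II, \emph{Lecture Notes in Math.}, Vol.~930, Springer, 1982.

\bibitem{CGT}
Ciliberto C., van der Geer G., Teixidor i Bigas M., On the number of parameters of curves whose Jacobians possess nontrivial endomorphisms, \emph{J.~Algebraic Geom.} \textbf{1} (1992), 215--229.

\bibitem{deJong}
de Jong A.J., Crystalline Dieudonn\'e module theory via formal and rigid geometry, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{82} (1995), 5--96.

\bibitem{deJongZhang}
de Jong A.J., Zhang S.-W., Generic abelian varieties with real multiplication are not Jacobians, in Diophantine Geometry, Ed. Norm., Pisa, 2007, 165--172.

\bibitem{Dragutinovic}
Dragutinovi\'c D., Supersingular curves of genus four in characteristic two, arXiv:2301.12897.

\bibitem{FvdG}
Faber C., van der Geer G., Complete subvarieties of moduli spaces and the Prym map, \emph{J.~Reine Angew. Math.} \textbf{573} (2004), 117--137.

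\bibitem{GMST}
Grushevsky S., Mondello G., Salvati Manni R., Tsimerman J., Compact subvarieties of the moduli space of complex abelian varieties, arXiv:2404.06009.

\bibitem{Harbater}
Harbater D., Moduli of $p$-covers of curves, \emph{Comm. Algebra} \textbf{8} (1980), 1095--1122.

\bibitem{HLX}
Hou X.-D., Leung K.H., Xiang Q., A generalization of an addition theorem of Kneser, \emph{J.~Number Theory} \textbf{97} (2002), 1--9.

\bibitem{Katz}
Katz N.M., Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration), \emph{Invent. Math.} \textbf{18} (1972), 1--118.

\bibitem{Kottwitz}
Kottwitz R.E., Isocrystals with additional structure, \emph{Compositio Math.} \textbf{56} (1985), 201--220.

\bibitem{LiOort}
Li K.-Z., Oort F., Moduli of supersingular abelian varieties, \emph{Lecture Notes in Math.}, Vol.~1680, Springer, 1998.

\bibitem{MoretBailly}
Moret-Bailly L., Familles de courbes et de vari\'et\'es ab\'eliennes sur $\mathbb P^1$, \emph{Ast\'erisque} \textbf{86} (1981), 109--140.

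\bibitem{PriesZhu}
Pries R., Zhu H.J., The $p$-rank stratification of Artin--Schreier curves, \emph{Ann. Inst. Fourier} \textbf{62} (2012), 707--726.

\bibitem{Rathmann}
Rathmann J., The uniform position principle for curves in characteristic $p$, \emph{Math. Ann.} \textbf{276} (1987), 565--579.

\bibitem{UrbanikYang}
Urbanik D., Yang Z., Special loci in the moduli of curves, arXiv:2610.08382.

\bibitem{vdGvdV}
van der Geer G., van der Vlugt M., On the existence of supersingular curves of given genus, \emph{J.~Reine Angew. Math.} \textbf{458} (1995), 53--61.

\end{thebibliography}

\end{document}
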